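\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\A}{\mathbb{A}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}

\title{Nontrivial Forms of Affine Three-Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14R10; Secondary 14R20, 13N15}
\keywords{affine space, real form, linearization problem, locally nilpotent derivation, wild automorphism}

\begin{document}

\begin{abstract}
Let $L/k$ be a quadratic extension of fields of characteristic zero and let $n\geq 3$. We construct a $k$-variety that becomes affine $n$-space over $L$, but carries no nontrivial action of the additive group over $k$. In particular, complex affine three-space has a nontrivial real form. The same construction gives a polynomial automorphism of $\mathbb C^3$ of order four that is not conjugate to a linear map. By theorems of Kambayashi, neither phenomenon occurs in dimension two.
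\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field of characteristic zero. A \emph{form} of $\A^n$ is a $k$-variety that becomes isomorphic to $\A^n$ over an algebraic closure of $k$; it is \emph{trivial} if it is already isomorphic to $\A^n$ over $k$. All forms of the line are trivial, and Kambayashi \cite{KambayashiForms} proved the same for the plane. In dimension three, triviality is known in the presence of a group action. Daigle and Kaliman \cite{DaigleKaliman} proved it for forms with a fixed-point-free action of the additive group $\mathbb G_a$, and Koras and Russell \cite{KorasRussell} for forms with an effective action of a reductive group of positive dimension; see also \cite{DuttaGuptaLahiri}.

A closely related matter is the linearization of automorphisms of finite order. Every finite group of automorphisms of $\mathbb C^2$ is conjugate to a linear group \cite{KambayashiActions}. Following the examples of Schwarz \cite{Schwarz}, nonlinearizable actions were found for various nonabelian finite groups, among them $S_3$ acting on $\mathbb C^4$ \cite{FreudenburgMoser}. Cyclic examples arise from any failure of cancellation for affine space, but this cannot happen on $\mathbb C^3$, since the plane has the cancellation property. On $\mathbb C^3$ the known results are positive: faithful actions of infinite reductive groups are linearizable \cite{KraftRussell}, and so are finite groups of tame automorphisms \cite{LamyPrzytycki}.

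Is every form of $\A^n$ trivial? Is every automorphism of $\mathbb C^n$ of finite order linearizable? Both are classical problems on affine space; see Kraft's survey \cite{Kraft}. We know of no earlier counterexample to the first in any dimension, or to the second in dimension three. We answer both in the negative, for every $n\geq3$.

\begin{theorem}\label{thm:forms}
Let $L/k$ be a quadratic extension and let $n\geq 3$. There is an affine $k$-variety $X$ such that $X_L\cong\A^n_L$ and $X$ has no nontrivial $\mathbb G_a$-action. Moreover, for a field extension $k'/k$, one has $X_{k'}\cong\A^n_{k'}$ if and only if $L$ embeds in $k'$ over $k$.
\end{theorem}

Thus $\A^3$ has a nontrivial form over $\mathbb R$, and infinitely many forms over $\mathbb Q$.

\begin{theorem}\label{thm:linearization}
For every $n\geq3$ there is an automorphism of $\A^n_{\mathbb Q}$ of order four that is not linearizable over any field of characteristic zero. For every $n\geq4$ there is such an automorphism of order two.
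\end{theorem}

The proof gives one more result.

\begin{theorem}\label{thm:generation}
The group of $k$-automorphisms of $k[u,v,w]$ is not generated by the automorphisms that fix at least one of $u,v,w$.
\end{theorem}

The subgroup in Theorem~\ref{thm:generation} contains all tame automorphisms, as well as Nagata's automorphism \cite{Nagata}, which Shestakov and Umirbaev \cite{ShestakovUmirbaev} proved to be wild. Their theory is not used here. We do not decide whether every involution of $\mathbb C^3$ is linearizable.

The construction has a parallel in Paran's work \cite{Paran} on polynomial rings over division rings. There, two nonunits whose commutator is a unit yield two different factorizations of one element, and factorizations are told apart by degrees and by comparison of coefficients. An earlier use of such a commutator is due to Ojanguren and Sridharan \cite{OjangurenSridharan}. Our commutator is one of automorphisms. We take two conjugate birational automorphisms $\alpha,\beta$ of $\A^n$, neither of them regular, whose commutator is a regular automorphism. The products $\alpha\beta$ and $\beta\alpha$ then give two coordinate systems on one polynomial ring, and conjugation interchanges them. Leading forms show that no coordinate system is compatible with conjugation.

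The maps $\alpha,\beta$ are automorphisms of Nagata's type with a denominator; related expressions occur in Freudenburg's local slice constructions \cite{FreudenburgSlice}. Passing to the leading part of a locally nilpotent derivation is Makar-Limanov's method \cite{MakarLimanov}, and our degree counts are instances of the usual Mason--Stothers argument.

Section~2 constructs the polynomial ring and its symmetry. Section~3 studies its ring of leading forms. In Section~4 we show that the symmetry preserves no nonzero locally nilpotent derivation, even up to a scalar, and in Section~5 we deduce the three theorems.

\section{A commutator construction}

Let $n=s+2\geq3$, let $L$ be a field of characteristic zero, and let $\xi\in L^\times$. In the polynomial ring
\[
 P=L[u,v,w,x_2,\ldots,x_s]
\]
in $n$ variables, put
\[
 x_1=uv-w^3,\qquad f=x_1x_2\cdots x_s,\qquad t=f-\xi,\qquad t'=f+\xi .
\]
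For $n=3$ this means $P=L[u,v,w]$ and $f=uv-w^3$. The subring $C=L[x_1,\ldots,x_s]$ is a polynomial ring, and $t,t'$ are comaximal prime elements of $C$.

We treat three cases at once. In each, $\sigma$ is a $k$-automorphism of $P$ that fixes the variables not mentioned.
\begin{enumerate}
\item[(I)] $L=k(\xi)$, where $\xi^2\in k$ and $\xi\notin k$, and $\sigma(\xi,u,v)=(-\xi,v,u)$.
\item[(II)] $L=k$, $\xi=1$, and $\sigma(u,v,w)=(v,-u,-w)$.
\item[(III)] $L=k$, $\xi=1$, $n\geq4$, and $\sigma(u,v,x_2)=(v,u,-x_2)$.
\end{enumerate}
The order of $\sigma$ is two, four and two, respectively. In all cases $\sigma(C)=C$, $\sigma f=\pm f$, and $\sigma$ interchanges $t$ and $t'$ up to sign. Also $\sigma^2$ fixes $C$ pointwise. Put
\[
 O=C[1/t'],\qquad K=C[1/(tt')],\qquad B=P[1/(tt')],\qquad \pi=\frac{t}{(t')^{8}} .
\]
Then $K=O[1/\pi]$, and $\sigma$ extends to $B$.

Let $\partial$ be the $L$-derivation of $P$ given by
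\[
 \partial u=0,\qquad \partial w=u^2,\qquad \partial v=3uw^2,\qquad \partial x_j=0\quad(j\geq2).
\]
It is locally nilpotent, it kills $x_1$, and it commutes with $\sigma^2$. Its conjugate $\partial'=\sigma\partial\sigma^{-1}$ also kills $C$, and
\[
 \partial'v=0,\qquad \partial'w=\pm v^2,\qquad \partial'u=\pm3vw^2 .
\]
Define $K$-automorphisms of $B$ by
\[
 \alpha=\exp\Bigl(\frac{(t')^8}{t}\,\partial\Bigr),\qquad
 \beta=\sigma\alpha\sigma^{-1}=\exp\Bigl(\pm\frac{t^8}{t'}\,\partial'\Bigr).
\]
Since $\sigma^2$ commutes with $\alpha$, we also have $\sigma\beta\sigma^{-1}=\alpha$. The map $\alpha$ fixes $u$, and sends $w$ and $v$ to
\begin{equation}\label{eq:w1v1}
 w_1=w+\frac{u^2}{\pi},\qquad
 v_1=v+\frac{3uw^2}{\pi}+\frac{3u^3w}{\pi^2}+\frac{u^5}{\pi^3}.
\end{equation}
In particular,
\begin{equation}\label{eq:surface}
 uv_1=w_1^3+x_1 .
\end{equation}
Put
\[
 A_0=\alpha\bigl(P[1/t']\bigr)=O[u,w_1,v_1].
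\]

\begin{lemma}\label{lem:stable}
The ring $A_0$ contains $\pi w$ and $\pi^3v$, and $\beta(A_0)=A_0$.
\end{lemma}

\begin{proof}
The formulas for $\alpha^{-1}$ are those of \eqref{eq:w1v1} with $-\pi$ in place of $\pi$. Hence $\alpha^{-1}(\pi w)$ and $\alpha^{-1}(\pi^3v)$ lie in $P[1/t']$, so that
\[
 S=O[u,\pi w,\pi^3v]\subseteq A_0 .
\]
The $O$-linear derivation $\pi^5\partial'$ preserves $S$, because it kills $v$ and
\[
 \pi^5\partial'u=\pm3(\pi^3v)(\pi w)^2,\qquad \pi^5\partial'(\pi w)=\pm(\pi^3v)^2 .
\]
By \eqref{eq:w1v1}, the elements $\pi^3u,\pi^3w_1,\pi^3v_1$ lie in $S$. Therefore $\pi^8\partial'$ sends $u,w_1,v_1$ into $S$, and so preserves $A_0$. Since $t^8/t'\in\pi^8O$, both $\beta$ and $\beta^{-1}$ are exponentials of locally nilpotent derivations that preserve $A_0$.
\end{proof}

\begin{proposition}\label{prop:commutator}
We have $\alpha\beta(P)=\beta\alpha(P)$. This subring $A$ of $B$ is a polynomial ring in $n$ variables over $L$, contains $C$, and satisfies
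\[
 \sigma(A)=A,\qquad A[1/t']=A_0,\qquad A[1/(tt')]=B .
\]
\end{proposition}

\begin{proof}
Put $A=\alpha\beta(P)$ and $A'=\beta\alpha(P)$. As $\sigma$ preserves $P$ and interchanges $\alpha$ and $\beta$ by conjugation, it interchanges $A$ and $A'$. The maps $\beta^{\pm1}$ preserve $P[1/t']$, so Lemma~\ref{lem:stable} gives
\[
 A[1/t']=A_0=\beta(A_0)=A'[1/t'].
\]
Applying $\sigma$, we get $A'[1/t]=A[1/t]$. Since $t$ and $t'$ are comaximal in $C$, each of $A,A'$ is the intersection of these two localizations. Hence $A=A'$. The remaining assertions hold because $\alpha\beta$ is a $K$-automorphism of $B$.
\end{proof}

Thus the commutator $\beta^{-1}\alpha^{-1}\beta\alpha$ is an automorphism of $P$. The isomorphism $\alpha\beta\colon P\to A$ identifies the restriction of $\sigma$ to $A$ with
\begin{equation}\label{eq:tau}
 \tau=(\alpha\beta)^{-1}\sigma(\alpha\beta)=\beta^{-1}\alpha^{-1}\beta\alpha\,\sigma ,
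\end{equation}
an automorphism of $P$ of the same order as $\sigma$.

\section{Leading forms}

The elements $u,w$ are algebraically independent over $K$, and $v=(w^3+x_1)/u$. So $B\subseteq K[u^{\pm1},w]$. We grade the latter ring by
\[
 \deg u=3,\qquad \deg w=2,\qquad \deg c=0\quad(0\neq c\in K).
\]
For $F\neq0$, let $\overline F$ be the homogeneous component of $F$ of largest degree, and let $\deg F$ be that degree. For a subring $M$, let $\overline M$ be the additive span of the leading forms of its nonzero elements. It is a graded subring of $K[u^{\pm1},w]$, canonically isomorphic to the associated graded ring of $M$.

We have $\overline v=w^3/u$, of degree three. The ring $B$ is spanned over $K$ by the monomials
\begin{equation}\label{eq:basis}
 u^iw^l\quad(i,l\geq0),\qquad v^jw^l\quad(j\geq1,\ l\geq0),
\end{equation}
whose leading forms are distinct monomials in $u^{\pm1},w$. These elements are therefore a $K$-basis of $B$, and likewise a $C$-basis of $P$. The degree of a linear combination is the largest degree of a basis element occurring in it. It follows that $\overline B=K[u,\overline v,w]$, with $K$-basis
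\begin{equation}\label{eq:graded-basis}
 u^iw^l\qquad(l\geq0,\ 3i+l\geq0).
\end{equation}
All degrees in $\overline B$ are nonnegative, and the part of degree zero is $K$.

The map $\sigma$ preserves $K$ and permutes the basis \eqref{eq:basis} up to sign, preserving degrees. It thus induces a graded automorphism of $\overline B$, again denoted by $\sigma$, which interchanges $u$ and $\overline v$ up to sign. Put $R=\overline A$. By Proposition~\ref{prop:commutator},
\[
 C\subseteq R,\qquad \sigma(R)=R,\qquad R[1/t']=\overline{A_0},\qquad R[1/(tt')]=\overline B .
\]

Extend the valuation $5\ord_t$ of $K$ to a valuation $\nu$ of $K[u^{\pm1},w]$, and of its fraction field, by
\[
 \nu\Bigl(\sum c_{il}u^iw^l\Bigr)=\min_{i,l}\,\bigl(5\ord_t(c_{il})+3i-4l\bigr).
\]
Note that $\nu\geq0$ on $O$, that $\nu(t)=\nu(\pi)=5$, and that $\nu(t')=0$. By \eqref{eq:w1v1},
\begin{equation}\label{eq:leading}
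 \overline{w_1}=\frac{u^2}{\pi},\qquad \overline{v_1}=\frac{u^5}{\pi^3},\qquad
 \nu(\overline{w_1})=1,\qquad \nu(\overline{v_1})=0 .
\end{equation}

\begin{lemma}\label{lem:valuation}
The following hold.
\begin{enumerate}
\item The valuation $\nu$ is nonnegative on $\overline{A_0}$.
\item Every $h\in\overline B$ with $\nu(h)\geq0$ is integral over $\overline{A_0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Consider
\[
 y=\pi v_1-uw_1^2=\pi v+2uw^2+\frac{u^3w}{\pi}.
\]
Then $\overline y=u^3w/\pi$ and $\nu(\overline y)=0$. Multiplying $y$ by $v_1$ and using \eqref{eq:surface}, we obtain
\[
 w_1^5=\pi v_1^2-x_1w_1^2-v_1y .
\]
Hence $O[w_1,v_1,y]$ is spanned over $O$ by the products
\[
 w_1^iv_1^jy^l\qquad(0\leq i\leq4,\ j,l\geq0).
\]
The leading form of such a product is a power of $\pi$ times $u^{2i+5j+3l}w^l$. This monomial determines $l$, then $i$ modulo five, and then $j$. So the leading forms of these products are linearly independent over $K$. Consequently the leading form of any nonzero element of $O[w_1,v_1,y]$ is an $O$-linear combination of them, and has $\nu\geq0$.

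Now let $0\neq F\in A_0$. By \eqref{eq:surface}, $v_1^NF\in O[w_1,v_1]$ for some $N$. Since $\nu(\overline{v_1})=0$, it follows that $\nu(\overline F)\geq0$.

(2) By \eqref{eq:graded-basis} and the definition of $\nu$, the element $h$ is an $O$-linear combination of monomials $\pi^mu^iw^l$ with
\[
 l\geq0,\qquad 3i+l\geq0,\qquad 5m+3i-4l\geq0 .
\]
Each of them is integral over $\overline{A_0}$, because
\[
 (\pi^mu^iw^l)^{15}=\pi^{3(5m+3i-4l)}\,(\pi^3\overline v)^{5l}\,(\overline{v_1})^{3i+l},
\]
and $\pi^3\overline v\in\overline{A_0}$ by Lemma~\ref{lem:stable}.
\end{proof}

In geometric terms, the next statement reflects the fact that $f$ has two fibers of multiplicity five on the normalization of $\Spec R$.

\begin{proposition}\label{prop:integral}
For every $L$-derivation $\delta$ of $R$, the element
\[
 h=\frac{(\delta f)^5}{(tt')^4}
\]
is integral over $R$.
\end{proposition}

\begin{proof}
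The derivation $\delta$ extends to the localization $R'=\overline{A_0}[1/\overline{v_1}]$ of $R$. By Lemma~\ref{lem:valuation}(1) and \eqref{eq:leading}, $\nu$ is nonnegative on $R'$, and
\[
 t=(t')^8\pi=(t')^8\,(\overline{v_1})^{-2}\,(\overline{w_1})^5 .
\]
Hence $\delta f=\delta t\in(\overline{w_1})^4R'$, and so $\nu(\delta f)\geq4$. Thus $h\in\overline B$ satisfies $\nu(h)\geq0$. By Lemma~\ref{lem:valuation}(2), $h$ is integral over $R[1/t']$. This means that $(t')^Nh$ is integral over $R$ for all large $N$.

Apply this to the $L$-derivation $\sigma^{-1}\delta\sigma$, and then apply $\sigma$. We find that $t^Nh$ is integral over $R$ for all large $N$. As $t^N$ and $(t')^N$ generate the unit ideal of $C$, the claim follows.
\end{proof}

\section{Locally nilpotent derivations}

We use the following standard fact \cite[Chapter~1]{FreudenburgBook}. Let $\delta$ be a nonzero locally nilpotent derivation of a domain $M\supseteq\mathbb Q$, and let $\kappa$ be the fraction field of its kernel. Then there is an element $z$, transcendental over $\kappa$, such that
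\begin{equation}\label{eq:slice}
 M\subseteq\kappa[z]\subseteq\Frac M,\qquad \delta=d/dz .
\end{equation}
In particular, $\delta$ kills every factor of a nonzero element of its kernel, and hence kills every subfield of $M$.

\begin{lemma}\label{lem:homogenization}
Let $E$ be a nonzero locally nilpotent derivation of $A$. There is a nonzero homogeneous locally nilpotent derivation $\overline E$ of $R$ with the following properties.
\begin{enumerate}
\item If $0\neq F\in A$ and $EF=0$, then $\overline E\,\overline F=0$.
\item If $\sigma E\sigma^{-1}=cE$ with $c\in L^\times$, then $\sigma\overline E\sigma^{-1}=c\overline E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend $E$ to a derivation of $B$. For $c\in K$ we have $Ec=\sum_j(\partial c/\partial x_j)Ex_j$, with $\partial c/\partial x_j\in K$. Expanding $F\in B$ in the basis \eqref{eq:basis} therefore gives
\[
 \deg EF\leq\deg F+\max\{\deg Eu-3,\ \deg Ev-3,\ \deg Ew-2,\ \max_j\deg Ex_j\},
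\]
where $\deg0=-\infty$. So $\deg EF-\deg F$ attains a finite maximum $d$ as $F$ runs over the nonzero elements of $A$.

Let $F_m$ denote the component of $F$ in degree $m$. For $F\in A$ with $\deg F\leq m$, set
\[
 \overline E(F_m)=(EF)_{m+d}.
\]
This is well defined by the choice of $d$, and defines a nonzero derivation of $R$, homogeneous of degree $d$. It is locally nilpotent, since $\overline E^{\,r}(F_m)=(E^rF)_{m+rd}$. Property (1) is immediate, and (2) holds because $\sigma$ preserves degrees.
\end{proof}

\begin{lemma}\label{lem:two-types}
Let $\delta$ be a nonzero homogeneous locally nilpotent derivation of $R$, extended to $\overline B$. Then $\delta$ kills $K$ and exactly one element $p$ of $\{u,\overline v\}$. Every homogeneous element of $\overline B$ killed by $\delta$ lies in $Kp^j$ for some $j\geq0$.
\end{lemma}

\begin{proof}
Write $R\subseteq\kappa[z]$ as in \eqref{eq:slice}, and suppose that $f$ has degree $e\geq1$ in $z$. The element $h$ of Proposition~\ref{prop:integral} is then a nonzero element of $\kappa(z)$, integral over $\kappa[z]$, and hence a polynomial in $z$. But its degree is
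\[
 5(e-1)-8e<0 .
\]
Thus $\delta f=0$. Since $f=x_1\cdots x_s$, the derivation $\delta$ kills each $x_j$. It therefore kills $K$ and is locally nilpotent on $\overline B$.

Let $\Omega$ be an algebraic closure of $\Frac K$. Extend $\delta$ to an $\Omega$-linear homogeneous locally nilpotent derivation of the domain
\[
 M=\overline B\otimes_K\Omega=\Omega[u,\overline v,w],\qquad u\overline v=w^3 .
\]
If $\delta w=0$, then $\delta$ kills the factors $u,\overline v$ of $w^3$, and so $\delta=0$. Hence $\delta w\neq0$, and $\delta$ does not kill both $u$ and $\overline v$.

Next, $\delta$ kills no element $b=u-\lambda\overline v$ with $\lambda\in\Omega^\times$. Suppose that it does, put $a=u+\lambda\overline v$, and apply \eqref{eq:slice} to $M$. We have
\[
 a^2-b^2=4\lambda w^3,
\]
where $b$ is a nonzero constant and $w$ is a nonconstant polynomial in $z$. So $a$ and $w$ are coprime, and $2\deg_za=3\deg_zw$. Differentiation gives $a\,\delta a=6\lambda w^2\,\delta w$. Thus $a$ divides $\delta w\neq0$, and $\deg_za<\deg_zw$, which is impossible.

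Now let $g\neq0$ be a homogeneous element of $M$ killed by $\delta$. Monomials \eqref{eq:graded-basis} of equal degree differ by powers of $u^2/w^3=u/\overline v$. So $g=u^iw^l\,q(u/\overline v)$, where $q$ is a polynomial of some degree $r$ with $q(0)\neq0$. The two extreme monomials of $g$ show that $3i+l\geq0$ and $l-3r\geq0$. Hence
\[
 u^iw^l/\overline v^{\,r}=u^{i+r}w^{l-3r}
\]
is one of the monomials \eqref{eq:graded-basis}, and is a product of powers of $u,\overline v,w$. Factoring $q$, we see that $g$ is a scalar times a product of elements among
\[
 u,\qquad \overline v,\qquad w,\qquad u-\lambda\overline v\quad(\lambda\in\Omega^\times).
\]
Each factor that occurs is killed by $\delta$. By the two preceding paragraphs, $g$ is a scalar times a power of $u$, or a scalar times a power of $\overline v$.

Finally, $M$ has transcendence degree two over $\Omega$, so by \eqref{eq:slice} the kernel of $\delta$ is larger than $\Omega$. Being graded, it contains a nonzero homogeneous element of positive degree. Thus $\delta$ kills one of $u,\overline v$.
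\end{proof}

\begin{proposition}\label{prop:no-derivation}
There is no nonzero locally nilpotent derivation $E$ of $A$ such that $\sigma E\sigma^{-1}=cE$ for some $c\in L^\times$.
\end{proposition}

\begin{proof}
Given such an $E$, Lemma~\ref{lem:homogenization} gives $\sigma\overline E\sigma^{-1}=c\overline E$ on $R$, and hence on $\overline B$. The kernel of $\overline E$ in $\overline B$ is then stable under $\sigma$. Since $\sigma$ interchanges $u$ and $\overline v$ up to sign, this kernel contains both of them or neither, contrary to Lemma~\ref{lem:two-types}.
\end{proof}

\section{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm:forms}]
Write $L=k(\xi)$ with $\xi^2\in k$, and work in case~(I). Let $A^\sigma$ be the ring of fixed elements and put $X=\Spec A^\sigma$. By Galois descent, $A^\sigma$ is a finitely generated $k$-algebra and $A^\sigma\otimes_kL=A$. Thus $X_L\cong\A^n_L$ by Proposition~\ref{prop:commutator}.

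A nontrivial $\mathbb G_a$-action on $X$ corresponds to a nonzero locally nilpotent derivation of $A^\sigma$. Its $L$-linear extension to $A$ is locally nilpotent and commutes with $\sigma$, which Proposition~\ref{prop:no-derivation} forbids. In particular, $X\not\cong\A^n_k$.

If $L$ embeds in $k'$ over $k$, then $X_{k'}\cong\A^n_{k'}$. Otherwise $L\otimes_kk'$ is a quadratic field extension of $k'$. The variety $X_{k'}$ is the result of the same construction for this extension, and so is not isomorphic to $\A^n_{k'}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linearization}]
Take the automorphism $\tau$ of \eqref{eq:tau}, in case~(II) for order four and in case~(III) for order two. It is defined over $\mathbb Q$, and its construction commutes with extension of the ground field. We may therefore assume that $k$ is algebraically closed.

A linear map of finite order is diagonalizable. So if $\tau$ were linearizable, then $A=k[F_1,\ldots,F_n]$ with $\sigma F_i=\zeta_iF_i$ and $\zeta_i\in k^\times$. The derivation $E=\partial/\partial F_1$ would satisfy $\sigma E\sigma^{-1}=\zeta_1^{-1}E$, contrary to Proposition~\ref{prop:no-derivation}.
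\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generation}]
Work in case~(II) with $n=3$, and put $\theta=\alpha\beta\colon P\to A$. Let $F_1,F_2,F_3$ be a coordinate system of $A$. No $F_i$ has degree zero. Indeed, such an element lies in $K$ and is fixed by $\theta$, so it is a coordinate of $P$ lying in $P\cap K=k[x_1]$. But every polynomial in $x_1=uv-w^3$ has a critical point at the origin.

Any two of the $F_i$ are killed by the partial derivative with respect to the third. By Lemmas~\ref{lem:homogenization} and~\ref{lem:two-types}, the three leading forms are therefore all $K$-multiples of positive powers of $u$, or all $K$-multiples of positive powers of $\overline v$. Call this alternative the \emph{type} of the system. Two systems with a common coordinate have the same type, whereas $\sigma$ changes the type of every system.

Suppose that $\tau=g_1\cdots g_r$, where each $g_i$ fixes one of $u,v,w$. Consecutive members of the sequence of coordinate systems
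\[
 \theta g_1\cdots g_i(u,v,w)\qquad(0\leq i\leq r)
\]
have a common coordinate. So $\theta(u,v,w)$ and $\theta\tau(u,v,w)=\sigma\theta(u,v,w)$ have the same type, a contradiction. The inverse of an automorphism fixing a variable fixes that variable too, so $\tau$ lies outside the subgroup in question.
\end{proof}

\section*{Declarations}

\subsection*{Use of AI}
The results and the text were produced by an AI system. The proofs have not been refereed or formally verified.

\subsection*{Data}
No data or computer calculations are used.

\end{document}
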